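\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbf Q}\newcommand{\Z}{\mathbf Z}\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}\newcommand{\A}{\mathbf A}\newcommand{\F}{\mathbf F}
\newcommand{\g}{\bar{\mathfrak g}}\newcommand{\n}{\mathfrak n}\newcommand{\bb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}\newcommand{\m}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\cU}{\mathcal U}\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\bH}{\mathbf H}\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Fr}{Frob}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}\newtheorem{coro}[equation]{Corollary}

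\title[The adjoint main conjecture in arbitrary rank]{On the main conjecture for adjoint Galois representations of unitary groups and for even symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove, up to a power of $p$, the cyclotomic main conjecture for the adjoint of an ordinary conjugate self-dual cuspidal representation of $GL_n$ over an imaginary quadratic field. The rank is arbitrary, $p$ is large, and there are hypotheses on the residual representation and on the field. We deduce the main conjecture for all the symmetric powers $\Sym^2,\Sym^6,\Sym^{10},\dots$ of a non-CM elliptic curve over $\Q$, each at a set of primes of density one, and for quadratic twists of $\Sym^4,\Sym^8,\dots$.
\end{abstract}
\maketitle

\section{Introduction}
Since the work of Hida and Wiles, the value at $s=1$ of an adjoint $L$-function has been understood as the size of a congruence module, and hence of a Selmer group. The main conjecture of Coates--Schmidt \cite{CS} and Greenberg \cite{Gr} predicts that the cyclotomic twists of this value describe the Selmer group over the cyclotomic tower. For $GL_2$, Urban \cite{U} built Euler systems out of the congruence modules of abelian base changes, and showed that one divisibility would follow from a conjectural equivariant formula for these modules. The purpose of this paper is to obtain both divisibilities from the same modules, with no conjecture and in every rank.

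We need some notation. Let $K$ be an imaginary quadratic field with character $\eta$, and let $p$ be a prime split in $K$. Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_n(\A_K)$, $n\ge2$. Let $\rho\colon G_K\to GL_n(O)$ be its Galois representation, where $O$ is a large finite extension of $\Z_p$. It extends to a homomorphism $r$ from $G_\Q$ to the group $\mathcal G_n(O)$ of \cite{CHT}. So $G_\Q$ acts on
$$\ad=\mathfrak{gl}_n(O)=\ad^0\oplus\,\eta,$$
and $L(s,\ad)$ is the Asai $L$-function of $\Pi$ twisted by $\eta^n$. We consider three hypotheses.

\begin{itemize}
\item[\bf(Ord)] $\Pi$ is unramified at $p$, and $\rho|_{G_{\Q_p}}$ is upper triangular. Its diagonal characters $\chi_i$ are unramified twists of $\epsilon^{-h_i}$, with $h_1<\dots<h_n$, and $\bar\chi_i/\bar\chi_{i+1}\ne\bar\epsilon$.
\item[\bf(Big)] The subgroup $\Delta\subset\bar\rho(G_K)$ generated by the $p$-elements is enormous.\footnote{That is, $\Delta$ is absolutely irreducible and has no quotient of order $p$, $H^0(\Delta,\g)=H^1(\Delta,\g)=0$, and each simple submodule of $\g$ has a non-zero vector fixed by some regular semisimple element of $\Delta$.} The reduction $\g$ of $\ad^0$ is a direct sum of pairwise non-isomorphic absolutely simple $\Delta$-modules $W_i$, with $[W_i,W_{i'}]\neq0$ for all $i,i'$. Some $\sigma\in G_K$ has $\bar\rho(\sigma)$ scalar and $\bar\epsilon(\sigma)\ne1$.
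\item[\bf(Cl)] $p\nmid h_K$, and the cyclotomic invariant $\lambda_p(K)$ equals $1$, its least possible value.
\end{itemize}

Let $\Gamma=\Gal(\Q_\infty/\Q)$ be the group of the cyclotomic $\Z_p$-extension. Put $\Lambda=\breve O[[\Gamma]]$, where $\breve O$ is the completed maximal unramified extension of $O$. For an ordinary lattice $M$, let $M^+$ be the step of the filtration at $p$ made up of the positive powers of $\epsilon$. Greenberg's Selmer group consists of the classes in $H^1(\Q_\infty,M\otimes\Q_p/\Z_p)$ that are locally trivial away from $p$ and unramified modulo $M^+$ at $p$. We write $X(M)$ for its Pontryagin dual, with scalars extended to $\Lambda$. Finally, $G(\psi)$ is the Gauss sum of $\psi$, and $\alpha_1,\dots,\alpha_n$ are the Satake parameters of $\Pi$ at our place above $p$, ordered by increasing valuation.

\begin{thm}\label{thm1}
There is a constant $p_0$, depending only on $h_1,\dots,h_n$, with the following property. Assume $p>p_0$, {\rm(Ord)}, {\rm(Big)} and {\rm(Cl)}. Then $X(\ad^0)$ is torsion. Moreover there are a period $\Omega\in\C^\times$ and a generator $\mathcal L$ of its characteristic ideal such that
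$$\psi(\mathcal L)=G(\psi^{-1})^{(n^2+n-2)/2}\prod_{i<i'}(\alpha_{i'}/\alpha_i)^{e}\cdot\frac{L(1,\ad^0\otimes\psi)}{\Omega}$$
for every character $\psi$ of $\Gamma$ of conductor $p^e>1$.
\end{thm}

Comparing two consecutive ranks isolates a single symmetric power.

\begin{thm}\label{thm2}
Let $j\ge1$, and let $f$ be a newform of even weight $k$ and trivial character. Let $p$ be a good ordinary prime, larger than a constant depending only on $j$ and $k$, and let $\alpha$ be the unit root. Assume that the image of $\bar\rho_f$ contains $SL_2(\F_p)$, and that $\alpha^2\not\equiv1$ if $k=2$. If $j$ is odd, put $\eta_j=1$. If $j$ is even, let $\eta_j$ be the character of a field $K$ in which $p$ splits and {\rm(Cl)} holds; such fields exist. Put $M_j=\Sym^{2j}\rho_f\otimes\det^{-j}\otimes\,\eta_j$.

Then $X(M_j)$ is torsion. There are $\Omega_j\in\C^\times$ and a generator $\mathcal L_j$ of its characteristic ideal such that, for $\psi$ as above,
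$$\psi(\mathcal L_j)=G(\psi^{-1})^{j+1}\Big(\frac{p^{k-1}}{\alpha^2}\Big)^{ej(j+1)/2}\,\frac{L\big(j(k-1)+1,\Sym^{2j}f\otimes\eta_j\psi\big)}{\Omega_j}.$$
\end{thm}

\begin{coro}\label{cor}
Let $E/\Q$ be an elliptic curve without complex multiplication, and let $j$ be odd. The conclusion of Theorem \ref{thm2} holds for $\Sym^{2j}E$ at a set of primes of density one.
\end{coro}

These statements give both the existence of the $p$-adic $L$-function and the main conjecture in $\Lambda[1/p]$, on the branch through the near-central point. If in Theorem \ref{thm1} the period is normalized by the congruence number, the $p$-adic $L$-function is $\varpi^a\mathcal L$ with $a\ge0$ (Theorem \ref{main}). We do not prove that $a=0$, and we have not computed $p_0$.

For $n=2$, Loeffler and Zerbes \cite{LZ} bounded the Selmer group from above, up to powers of $p$, with Asai--Flach classes. Sangiovanni Vincentelli and Skinner have constructed another Euler system in this case, and Urban \cite{U2} studied the opposite bound through Eisenstein congruences. Symmetric powers of CM forms reduce to Rubin's main conjecture. To our knowledge, neither divisibility was known for a general $\Pi$ with $n\geq3$, or for $\Sym^{2j}$ of a non-CM form with $j\ge2$.

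The proof uses no Euler system argument. We first show that twisted adjoint $L$-values define an element $\theta$ over the deformation ring. On the algebraic side there is the determinant $\xi$ of a Selmer complex. The integrality of $\theta$ over a cyclic $p$-extension says, roughly, that $\prod_\psi\theta(\psi)$ divides $\prod_\psi\xi(\psi)$. For a single $\Pi$ this is just an inequality of valuations. We then place $\Pi$ in a patched family in which $\xi$ is irreducible, apart from Euler factors. There, unique factorization forces $\xi$ to divide $\theta$.

Several ingredients have earlier sources. The behaviour of congruence modules under base change was studied by Hida \cite{Hi}. The cycle of $GL_n$ over the totally real field is used in \cite{GHL,TU,Ri}. For $n=2$, its pairing with an Eisenstein class gives the $p$-adic Asai $L$-functions of \cite{LW,Na}. The use of the functional equation to restore Euler factors goes back to Schmidt and Hida. Our families combine Taylor--Wiles patching, Ramakrishna's lifting method \cite{Ra}, and horizontal characters like those of Kurihara and of \cite{KN}. Controlling a Cassels--Tate pairing by commutators is in the spirit of A.~Smith's work on Selmer groups of twists.

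Section 2 constructs $\xi$ and $\theta$ and compares them under base change. Section 3 constructs the families and proves the theorems.

\medskip\noindent{\bf Notations.} We identify $\C$ with $\C_p$ and embed $K$ in it; this fixes a place above $p$. The uniformizer of $O$ is $\varpi$ and its residue field is $\F$. We enlarge $O$ freely, since divisibilities descend by faithful flatness. The cyclotomic character is $\epsilon$. Frobenius elements are geometric unless stated otherwise, and $\psi(v)=\psi(\Fr_v)$. The group $\Gamma$ acts on duals by $(gx)(s)=x(gs)$, $\gamma_0$ is a generator, and $\Gamma_m=\Gal(\Q_m/\Q)$ is the quotient of order $p^m$. We write $\doteq$ for equality up to a unit, and $\n\subset\bb$ for the strictly upper and upper triangular matrices. We always assume $p>n^2+7$ and $p>h_n-h_1+2$. Then $\bar\chi_i/\bar\chi_{i'}\ne1,\bar\epsilon$ for all $i\ne i'$. Temperedness and local-global compatibility are known for the representations we consider, and are used freely.

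\section{Congruence modules for unitary groups}

\subsection{Ordinary deformation rings}
Let $F$ be an abelian extension of $\Q$ whose degree $d$ is a power of $p$. Let $S$ be a finite set of primes containing $p$ and the primes where $\Pi$ or $KF$ ramifies. Our hypotheses on $\bar\rho$ persist over $F$. Let $R=R_F^S$ be the universal deformation ring of $\bar r|_{G_{F,S}}$ for the following problem. The multiplier is fixed, and at $v|p$ the deformation is triangular with characters $\epsilon^{-h_i}$ on inertia. Put $\breve R=R\otimes_O\breve O$.

\begin{prop}\label{RT}
$R$ is reduced, finite and flat over $O$, and has the form $O[[X_1,\dots,X_h]]/(f_1,\dots,f_h)$. Its $\bar\Q_p$-points correspond to the conjugate self-dual cuspidal representations $\Pi'$ of $GL_n(\A_{KF})$ that have the given weight, lift $\bar\rho$, are unramified outside $S$, and are unramified and ordinary at $p$.
\end{prop}
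\begin{proof}
We use three theorems on ordinary automorphic $\bar\rho$ whose image over $KF(\mu_p)$ is adequate. Ordinary polarized lifts are automorphic \cite[Thm.~2.4.1]{BGGT}. The ordinary deformation ring of fixed weight is finite over $O$ \cite[Thm.~2.4.2]{BGGT}; by \cite[Lemma 1.2.3]{BGGT} we may first make a solvable base change to split the places of $S$. Finally, $H^1_g(F,\ad)=0$ at each such lift \cite[Thm.~A]{Al}.

The local condition at $v|p$ is smooth \cite[\S2.4.2]{CHT}. Obstruction theory then gives as many relations as generators, so finiteness implies flatness. Ordinary representations are semistable, so the third theorem shows that $R[1/p]$ is \'etale. There is no monodromy at $p$ because $\bar\chi_i/\bar\chi_{i'}\neq\bar\epsilon$.
\end{proof}

Let $J_F=\det(\partial f_i/\partial X_{i'})$. It generates the Fitting ideal of $\Omega_{R/O}$, so its value at $\Pi'$ is the congruence number. By Tate's theorem \cite[Appendix]{MR},
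\begin{equation}\label{tate}
J_F^{-1}R\ \text{ is the dual of }R\text{ for the trace form.}
\end{equation}

\subsection{Selmer complexes}
Let $M$ be $\ad$, $\ad^0$ or $\eta$, formed with the universal deformation. Thus $M^+$ is $\n$, $\n$ or $0$. Let $\ft_M\subset M/M^+$ be the diagonal part, of rank $n$, $n-1$ or $1$. For a residually trivial character $\Psi$ of $G_{F,S}$ with values in a complete local $R$-algebra, put
$$C_M(\Psi)=\mathrm{Cone}\Big(R\Gamma(G_{F,S},M\otimes\Psi^{-1})\to\bigoplus_{v|p}R\Gamma(F_v,M/M^+\otimes\Psi^{-1})\Big)[-1].$$
This complex is perfect and commutes with change of coefficients \cite{Ne}. Its residual cohomology lies in degrees $1$ and $2$, and its Euler characteristic is $0$. So it is given by a square matrix, whose determinant $\xi_M^S(\Psi)$ is defined up to a unit. We write $\xi$, $\xi^0$, $\xi^\eta$ in the three cases, so that $\xi\doteq\xi^0\xi^\eta$.

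For any Galois lattice $W$ in place of $\Psi^{-1}$, define $C^*_M(W)$ by adding $\bigoplus_{v|p}R\Gamma(G_{F_v}/I_v,\ft_M\otimes W^{I_v})$ to the source of the arrow. Let $\xi^*_M$ be its determinant.

From now on $\xi_M$ refers to $F=\Q$. If $\psi$ is a finite order character ramified at $p$, then $\xi^*_M(\psi)=\xi_M(\psi)$. The evident exact triangles give
\begin{align}
\xi_M(\Psi)&\doteq(1-\Psi(p))^{\mathrm{rk}\,\ft_M}\,\xi_M^*(\Psi)&&\text{if $\Psi$ is unramified at }p,\label{triv}\\
\xi_M^{S\cup\{v\}}(\Psi)&\doteq L_v(1,M\otimes\Psi)^{-1}\,\xi_M^S(\Psi)&&\text{over }R^S_\Q,\text{ if }v\notin S.\label{euler}
\end{align}

\begin{lem}\label{jac}
The image of $J_F$ under $R_F\to R_\Q$ is $\prod_\psi\xi^*(\psi)$ up to a unit, where $\psi$ runs over the characters of $\Gal(F/\Q)$. In particular, $\xi^*(\psi)$ vanishes at no point $\Pi'$.
\end{lem}
\begin{proof}
Let $C^*_F$ be the complex $C^*_{\ad}(O)$ over $F$. The functor $N\mapsto H^1(C_F^*\otimes N)$ classifies first order deformations. It is represented both by $\Omega_{R_F/O}$ and by the cokernel of the transposed differential. So $J_F\doteq\det C^*_F$.

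By Shapiro's lemma, $C_F^*\otimes R_\Q=C_{\ad}^*(W)$ with $W=O[\Gal(F/\Q)]$. Let $W'\subset W$ be the sum of the eigenlines. The cone of $C_{\ad}^*(W')\to C_{\ad}^*(W)$ is a successive extension of complexes $\mathcal P/\varpi$, with $\mathcal P$ equal to $C_{\ad}(1)$ or $R\Gamma(\F_p,\ft_{\ad})$. These $\mathcal P$ have Euler characteristic $0$, so the two determinants agree up to a unit.
\end{proof}

\begin{lem}\label{char}
Specialize at $\Pi$, and let $\Psi$ be the tautological character of $\Gamma$. Then $X(M)$ is torsion, and its characteristic ideal is generated by $\xi_M(\Psi)\prod_{v\in S-\{p\}}L_v(1,M\otimes\Psi)$. For $M=\eta$ this ideal is $(\gamma_0-1)$.
\end{lem}
\begin{proof}
By Lemma \ref{jac}, $\xi_M(\Psi)\neq0$. So $C_M(\Psi)\otimes O[[\Gamma]]^\vee$ has no $H^2$, and the dual of its $H^1$ has characteristic ideal $(\xi_M(\Psi))$. This $H^1$ is an extension of the strict $S$-imprimitive Selmer group by the local invariants $\ft_M\otimes\Q_p/\Z_p$. Since $H^2=0$, the quotient of Greenberg's $S$-imprimitive group by the strict one is the whole unramified local group, which is again $\ft_M\otimes\Q_p/\Z_p$. Imposing the conditions at $S-\{p\}$ removes exactly the Euler factors \cite[Cor.~2.3, Prop.~2.4]{GV}. For $M=\eta$ the ideal is divisible by $\gamma_0-1$, by \eqref{triv}. It has $\lambda=1$ by (Cl), and $\mu=0$ by Ferrero--Washington.
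\end{proof}

\subsection{Twisted adjoint $L$-values}
For a point $\Pi'$ of $R_F$ and a character $\psi$ of $G_{F,S}$ of $p$-power order, put
\begin{align*}
\cA(\psi)&=L^S(1,\ad\otimes\psi)\prod_{v|p}\gamma_v(1,\bb\otimes\psi)^{-1},\\
\cA^*(\psi)&=L^S(1,\ad\otimes\psi)\prod_{v|p}L_v(1,\ad\otimes\psi)\,\varepsilon_v(1,\bb\otimes\psi)^{-1}.
\end{align*}
The local factors are those of the Weil--Deligne representations, for the standard additive character and self-dual measures. By the theorems of Jacquet--Shalika and Shahidi, $\cA^*(\psi)$ is finite and non-zero. For $F=\Q$ we have $\cA(\psi)=\cA^*(\psi)$ if $\psi$ is ramified at $p$. Otherwise
\begin{equation}\label{trivan}
\frac{\cA(\psi)}{\cA^*(\psi)}=(1-\psi(p)^{-1})^n\prod_{i<i'}\Big(1-\frac{\alpha_{i'}}{\psi(p)\alpha_i}\Big)\Big(1-\frac{\psi(p)\alpha_{i'}}{p\,\alpha_i}\Big).
\end{equation}
Here $\alpha_{i'}/\alpha_i\in p^{h_{i'}-h_i}R^\times$, and the product over $i<i'$ is a unit by (Ord).

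\begin{thm}\label{integral}
Assume $p>p_0$. Let $G$ be a finite abelian $p$-quotient of $G_{F,S}$.
\begin{itemize}
\item[(i)] There is $\theta^S_F\in\breve R[G]$ whose value at $(\Pi',\psi)$ is $J_F\,\cA(\psi)/\cA^*(1)$.
\item[(ii)] Let $F=\Q$ and $S_0\subset S-\{p\}$. The same holds for these values multiplied by $\prod_{v\in S_0}\gamma_v(0,\ad\otimes\psi^{-1})$. If $S_0\ne\emptyset$ and $G$ is unramified at $p$, we may moreover replace $\cA(\psi)$ by $\cA^*(\psi)$.
\end{itemize}
\end{thm}

The proof occupies the rest of this subsection. By \eqref{tate}, for (i) it is enough to show that
\begin{equation}\label{goal}
\psi\mapsto\sum_{\Pi'}t(\Pi')\,\cA(\psi)/\cA^*(1)\quad\text{lies in $\breve O[G]$ for all }t\in R.
\end{equation}
The same applies to (ii). Units of $\breve R[G]$ inside the sum may be ignored. We will write the sum as an intersection number.

\subsubsection{Two integral classes}
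Let $\bH=GL_{n/F}$, with centre $Z$, and let $\bG=(\mathrm{Res}_{KF/F}GL_n)/Z$. Let $X$, $Y$, $\bar Y$ be the locally symmetric spaces of $\bG$, $\bH$, $\bH/Z$. We use connected maximal compact subgroups, and for $Y$ we also divide by $\R_{>0}$. These spaces are oriented orbifolds. Their isotropy groups have order prime to $p$, because $[KF(\mu_p):KF]=p-1>n^2$. With $b=dn(n-1)/2$ we have
$$\dim X-\dim\bar Y=b,\qquad\dim Y=b+dn-1.$$
The coefficient system $\mathcal V$ of our weight is a lattice in a representation of the form $V\otimes V^\vee$. The vector $\mathrm{id}_V$ and the trace are $\bH$-invariant.

Fix a level $\cU$ for $\bG$, hyperspecial outside $S$, and let $\cU_2=\cU\cap(\bH/Z)$. The cycle $\bar Y(\cU_2)$, weighted by $\eta^{n-1}(\det)\,\mathrm{id}_V$, defines a class $\mathcal Z\in H^b(X(\cU),\mathcal V)$. The Hecke algebra outside $S$ maps onto $R$ \cite[Lemma 2.1.12]{CHT}. Let $\m$ be the corresponding maximal ideal. As $\bar\rho$ is absolutely irreducible, we have $H^*_c(X,\mathcal V)_\m=H^*(X,\mathcal V)_\m$, and this is cuspidal after inverting $p$ (\cite[Thm.~4.2]{NT1}, \cite[Thm.~2.4.10]{ACC}). These results concern $GL_n$; they pass to $\bG$ by the spectral sequence of equivariant cohomology for the centre. So $\mathcal Z_\m$ has compact support.

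Let $\varphi_\infty$ be the Mathai--Quillen Gaussian Thom form of $(F\otimes\R)^n$. It is a product over the real places. Let $\Phi$ be a Schwartz function on $\A_{F,f}^n$ with values in $\breve O$, standard outside $S$, fixed by a level $\cU_1$, and with $\Phi(0)=0$. Take the Mellin transform along $\R_{>0}$ of $\sum_{x\in F^n}\Phi(xh_f)\,x^*\varphi_\infty$. Its value at $s=0$ is a closed $(dn-1)$-form $E(\Phi)$ on $Y(\cU_1)$, which represents the Nori--Sczech class \cite{BCG}.

For a prime $m\notin S$, let $\Phi_m$ be $\Phi$ with the lattice at $m$ multiplied by $m^{-1}$. The class of $m^{dn}E(\Phi)-E(\Phi_m)$ is integral. Indeed it is a combination, with coefficients $\Phi(x)$, of pull-backs by torsion sections of the polylogarithm with residue $m^{dn}[0]-[m\text{-torsion}]$, and this polylogarithm is defined over $\Z[1/m]$ \cite[\S1]{BKL}.

Let $\mathcal T=\otimes_{v\in S}\mathcal T_v$ be an integral Hecke correspondence from $\cU$ to a level containing the image of $\cU_1$. For $t$ in the Hecke algebra put
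$$I(t,\psi)=\int_{Y(\cU_1)}\eta^n\psi^{-1}(\det)\;E(\Phi)\wedge\mathrm{tr}(\mathcal T\,t\,\mathcal Z_\m).$$
Take $m$ split in $K$ and a primitive root modulo $p$. Smoothing at $m$ multiplies $I$ by $m^{dn}-\psi(m)^{\pm n}$, which is a unit. Hence $I(t,\cdot)\in\breve O[G]$.

\subsubsection{Spectral expansion}
We form Whittaker models with the character $\mathbf e(x)=\mathbf e_F(\mathrm{Tr}(x/\sqrt{d_K}))$, which is trivial on $\A_F$. At $S$ and at infinity we use self-dual additive measures and $dg=|\det g|^{-n}\prod dg_{ii'}$. Elsewhere, maximal compact subgroups have volume $1$. Let $N\subset P$ be the unipotent and mirabolic subgroups. Put
\begin{gather*}
\langle W,W'\rangle=\int_{(N\backslash P)(KF_v)}WW',\qquad \ell_v(W)=\int_{(N\backslash P)(F_v)}W\,\eta^{n-1}(\det),\\
Z_v(s,W,\Phi,\psi)=\int_{(N\backslash\bH)(F_v)}W(h)\Phi(e_nh)\,\eta^n\psi(\det h)|\det h|^s\,dh .
\end{gather*}
We recall three factorizations (\cite{Fl}, \cite[Props.~3.1, 3.2]{Zh}). A star denotes the residue at $s=1$.
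\begin{itemize}
\item The Petersson product on $\bG$ is $2n\,L^{S,*}(\Pi'\times\tilde\Pi')/\zeta_F^{S,*}$ times $\prod\langle\ ,\ \rangle$.
\item The period over $\bH/Z$ against $\eta^{n-1}$ is $n\,L^{S,*}(\ad\otimes\eta)/\zeta_F^{S,*}$ times $\prod\ell_v$. It vanishes unless $\Pi'$ is conjugate self-dual. In that case the pole does occur, since $\Pi'$ is regular algebraic (see \cite{GHL}).
\item Flicker's integral against the mirabolic Eisenstein series is $L^S(s,\ad\otimes\psi)\prod Z_v$.
\end{itemize}
Integration against $E(\Phi)$ is Flicker's integral for $\psi^{-1}$ at $s=0$. By Poisson summation it equals the integral for $\psi$ at $s=1$, with data $\hat\Phi$ and $\widetilde W(g)=W(w_0{}^tg^{-1})$. Let $W_v$ be the $\cU_v$-fixed vector such that $\langle W_v,\cdot\rangle=\ell_v$ on $\cU_v$-fixed vectors. Since $L(\Pi'\times\tilde\Pi')=L(\ad)L(\ad\otimes\eta)$, we obtain, up to a sign and a power of $2$,
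\begin{equation}\label{spec}
I(t,\psi)=\frac{c_\infty^d\vol\cU}{\vol\cU_1\vol\cU_2}\sum_{\Pi'}t(\Pi')\frac{L^S(1,\ad\otimes\psi)}{L^S(1,\ad)}\prod_{v\in S}Z_v(1,\widetilde{\mathcal T_vW_v},\hat\Phi_v,\psi).
\end{equation}
Here $c_\infty$ is the contribution of one real place. The archimedean component of $\Pi'$ is determined by the weight, and its bottom and top cohomology groups are lines. So $c_\infty$ depends only on $h_1,\dots,h_n$, up to a power of $|d_K|^{1/4}$ coming from the choice of $\mathbf e$.

\subsubsection{The real places}
\begin{lem}
$c_\infty$ is a non-zero algebraic number.
\end{lem}
\begin{proof}
We compute one intersection number, with $F=\Q$ and $\psi=1$. Identify $\bH\backslash\mathrm{Res}_{K/\Q}GL_n$ with $\mathcal S=\{g:g\bar g=1\}$, on which $\bH$ acts by conjugation. Choose a prime $v_0$ split in $K$ and a prime $v_1|d_K$. Choose a totally real field $L$ of degree $n$ in which $v_0$ is inert and $v_1$ is unramified, and identify $\Q^n$ with $L$. By weak approximation there is $\delta\in LK$, of norm one over $L$, with three properties. It is regular, $\mathrm{tr}(\delta^{\pm1}|V)\ne0$, and some supercuspidal character of $\mathcal S(\Q_{v_0})=GL_n(\Q_{v_0})$ is non-zero at $\delta$. The centralizer of $\delta$ in $\bH$ is the torus $L^\times$.

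We choose $\bar\Q$-valued test functions $\varphi$ on $\mathcal S(\A_f)$ and $\Phi$, standard at almost all places. At $v_0$, take for $\varphi_{v_0}$ a compactly supported supercusp form with non-zero orbital integral at $\delta$. At the other bad places, take $\varphi_v$ concentrated near $\delta$. Take for $\Phi$ Tate's standard function for the character $\eta_L$. Then $\Phi_{v_1}(0)=0$.

Take an invariant Thom form, supported in a tube, for the symmetric space of $\bH/Z$ inside that of $\bG$. Tensor it with $\mathrm{id}_V$ and $\varphi$, and sum over $\mathcal S(\Q)$ with the twist $\eta^{n-1}$. The resulting form $\Theta$ represents a class $\mathcal T\mathcal Z$. It is cuspidal because of $\varphi_{v_0}$, hence rapidly decreasing, and it differs from its harmonic part by the differential of a rapidly decreasing form. So \eqref{spec} applies, and
$$\int_Y\eta^n(\det)\,E(\Phi)\wedge\mathrm{tr}\,\Theta\ \in\ c_\infty\bar\Q .$$
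Indeed the ratio of $L$-values is $1$, and the local integrals are values of rational functions defined over $\bar\Q$.

Only finitely many characteristic polynomials contribute to $\Theta|_Y$. After shrinking the support of $\varphi_{v_1}$, only the orbit of $\delta$ does. The two totally geodesic submanifolds attached to $\delta$ meet in the flat of $(L\otimes\R)^\times$. This flat has the expected dimension $n-1$, so the intersection is transversal. Thus $\mathrm{tr}\,\Theta|_Y$ has compact support and is dual to a weighted sum of compact tori.

On the flat, $\varphi_\infty$ is a product of one-variable odd Gaussians. So the integral of $E(\Phi)$ over these tori unfolds to Tate's integral for $\eta_L$ at $s=0$. The result is the product of $\mathrm{tr}(\delta^{\pm1}|V)$, of $L(0,\eta_L)$, of the orbital integral at $v_0$, and of non-zero algebraic constants. It is algebraic and non-zero.
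\end{proof}

We take $p_0$ so large that $c_\infty\in\breve O^\times$ for every $p>p_0$.

\subsubsection{The places $v\in S$ above a prime $\ell\neq p$}
We use Howe vectors. For large $m$, choose $a\in F_v^\times$ such that $\mathbf e(a\,\cdot)$ has conductor $\ell^{2m}$. Let $\mathcal J$ be the conjugate of $1+\ell^mM_n(\mathfrak o_{KF_v})$ by $\mathrm{diag}(a^{n-1},\dots,1)$. Then $\vartheta(g)=\mathbf e(\sum g_{i,i+1})$ is a character of $\mathcal J$, trivial on $\mathcal J\cap\bH$.

For $m$ large, each of the finitely many $\Pi'_v$ has a $\vartheta$-eigenvector $W$ with $W(1)=1$: average any Whittaker function with $W(1)=1$ over $N\cap\mathcal J$. The restriction to $P$ of an eigenvector is supported on $N(P\cap\mathcal J)$. Indeed, equivariance under the last column forces $g\in GL_{n-1}$ into the product of its mirabolic subgroup with $\mathcal J$, and one continues by induction. So $W$ is unique. Also, $\widetilde W(gw_0)$ is the analogous vector of the contragredient.

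Take $\cU_v=\ker\vartheta$, let $\mathcal T_v$ be the projector onto $\vartheta$, and let $\cU_{1,v}$ be a small pro-$\ell$ group. Let $\hat\Phi_v$ be the characteristic function of a small ball around $e_nw_0$. All the local integrals and volumes in \eqref{spec} are then volumes of pro-$\ell$ groups. So $v$ contributes a unit.

For $v\in S_0$, let instead $\Phi_v$ be the characteristic function of a small ball around $e_n$. Then $\Phi_v(0)=0$, and $Z_v(s,W,\Phi_v,\psi^{-1})$ is a constant unit. The $\gamma$-factor in Flicker's local functional equation is the Galois-theoretic one, up to values of the central and twisting characters, a root of unity and a power of $\ell$ \cite{BP}. So $v$ contributes a unit times $\gamma_v(0,\ad\otimes\psi^{-1})$.

\subsubsection{The places $v|p$}
Write $\Pi'_v=I(\nu)\otimes I(\nu')$, induced from the lower Borel subgroup $\bar B$. The $\nu_i$ are ordered by increasing valuation, and $\nu'_i=\nu_{n+1-i}^{-1}$. For $i<i'$ put $x_{ii'}=\nu_{i'}\nu_i^{-1}(\varpi_v)$. As in \eqref{trivan}, $1-x_{ii'}$ and $1-x_{ii'}/q_v$ are units of $R$. Let $\mathfrak o$ be the ring of integers of $F_v$, and let $f^0,f'^0$ be the spherical sections. We attach Whittaker functions to sections by Jacquet's integral. Take $\cU_v$ hyperspecial. Then
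\begin{equation}\label{sph}
\frac{\vol\cU_v}{\vol\cU_{2,v}}W_v=\frac{\vol GL_n(\mathfrak o)}{\langle W_{f^0},W_{f'^0}\rangle}\,W_{f^0}\otimes W_{f'^0}\doteq\frac{\varepsilon_v(1,\bb)}{L_v(1,\ad)}\,W_{f^0}\otimes W_{f'^0}.
\end{equation}
If the additive character has conductor $\mathfrak o$, the last step is the Casselman--Shalika formula. Scaling the character by $a$ multiplies both scalar factors by $|a|^{n(n+1)/4}\prod_{i<i'}\nu_i\nu_{i'}^{-1}(a)$, so it holds in general.

Let $f^{\rm ord}$ be the section whose restriction to $N$ is the characteristic function of $N(\mathfrak o)$. By the Gindikin--Karpelevich formula, the ordinary projector at Iwahori level $\mathrm{Iw}$ sends $f^0$ to
$$\prod_{i<i'}\frac{1-x_{ii'}/q_v}{1-x_{ii'}}\,f^{\rm ord}\doteq f^{\rm ord}.$$
Let $\mathcal K=1+p^eM_n(\mathfrak o)$ with $e$ large, and let $\tau=\mathrm{diag}(p^{e(n-1)},\dots,1)$. With Hida's normalization, the correspondence $[\mathcal K\tau\mathrm{Iw}]$ is integral. Its coset representatives are $N(p^e\mathfrak o)/\tau N(\mathfrak o)\tau^{-1}$. So it sends $f^{\rm ord}$ to the unit eigenvalue of $U_\tau$ times $f_e$, where $f_e$ is supported on $\bar B\mathcal K$ and equals $1$ on $\mathcal K$.

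Li, Liu, Su and Sun \cite{LLSS} give $z,z'\in GL_n(\Z)$ such that $(\bar Bz,\bar Bz',e_n)$ has open orbit and trivial stabilizer under $GL_n$. Their main theorem states that, for unitary $\nu,\nu'$ and $0<\mathrm{Re}\,s<1$,
$$\int_{GL_n(F_v)}f(zg)f'(z'g)\Phi(e_ng)|\det g|^sdg=\pm\prod_{i+i'\le n}\gamma(s,\nu_i\nu'_{i'})\cdot Z_v(s,W_f\otimes W_{f'},\Phi,1).$$
We apply this with $\nu'$ twisted by $\psi^{-1}$. The product is then $\gamma_v(s,\n\otimes\psi^{-1})$.

On each factor, let $\mathcal T_v$ be the ordinary projector, followed by $[\mathcal K\tau\mathrm{Iw}]$, followed by translation by $z^{-1}$ or $z'^{-1}$. Let $\Phi_v$ be the characteristic function of $e_n+p^e\mathfrak o^n$, so $\Phi_v(0)=0$, and let $\cU_{1,v}=\mathcal K$. After increasing $p_0$, the orbit map is an open immersion over $\Z_p$. The integrand is then a unit times the characteristic function of $\mathcal K$, and its volume cancels $\vol\cU_{1,v}$. By the local functional equation, $v$ contributes the scalar in \eqref{sph} times
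$$\frac{\gamma_v(0,\ad\otimes\psi^{-1})}{\gamma_v(0,\n\otimes\psi^{-1})}=\pm\gamma_v(1,\bb\otimes\psi)^{-1}.$$

The representations that survive in \eqref{spec} are exactly the points of $R$. This proves \eqref{goal}, and its variant with $S_0$. For the last assertion of (ii), take $\mathcal T_p=1$ and $\Phi_p$ standard; the condition $\Phi(0)=0$ now holds because $S_0\ne\emptyset$. This proves Theorem \ref{integral}.\qed

\subsection{Base change}
Write $\theta=\theta_\Q$. By Lemma \ref{jac} and \eqref{euler}, for $v\notin S$ we have over $R^S_\Q$
\begin{equation}\label{euleran}
\theta^{S\cup\{v\}}(\Psi)\doteq L_v(1,\ad\otimes\Psi)^{-1}\theta^S(\Psi).
\end{equation}
Let $G$ be a finite abelian $p$-quotient of $G_{\Q,S}$ that surjects onto $\Gal(F/\Q)$. Let $\psi$ run over the characters of $\Gal(F/\Q)$. For $x$ in a group ring of $G$, define $\Nm_Fx$ by $(\Nm_Fx)(\chi)=\prod_\psi x(\psi\chi)$.

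\begin{coro}\label{bc}
Suppose that $F$ has only one place above $p$. The image of $\theta_F$ in $\breve R_\Q[G]$ is $\kappa_F\Nm_F\theta$, where $\kappa_F\in\breve R_\Q[1/p]$ satisfies
$$\kappa_F\prod_{\psi\ne1}\theta(\psi)\doteq\prod_{\psi\neq1}\xi(\psi).$$
In particular, $\prod_{\psi\ne1}\theta(\psi)$ divides $\prod_{\psi\ne1}\xi(\psi)\cdot\Nm_F\theta$.
\end{coro}
\begin{proof}
By Artin formalism, the value of $\theta_F$ at $\chi|_{G_F}$ is $J_F\prod_\psi\cA(\psi\chi)/\cA^*(\psi)$. So $\kappa_F=J_F/\prod_\psi\theta^*(\psi)$, where $\theta^*(\psi)=J_\Q\cA^*(\psi)/\cA^*(1)$. Now apply Lemma \ref{jac}. The trivial character cancels. For the others, $\xi^*(\psi)/\theta^*(\psi)\doteq\xi(\psi)/\theta(\psi)$ by \eqref{triv} and \eqref{trivan}.
\end{proof}

\section{Congruences and the main conjecture}

We now fix $S$, containing $p$ and the primes where $\Pi$ or $K$ ramifies. Whatever primes are added to it below, we put
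$$\xi^\flat(\Psi)=\xi^0(\Psi)\prod_{v\in S-\{p\}}L_v(1,\eta\Psi)^{-1}.$$

We will choose auxiliary primes depending on an index $j$, and take limits along a fixed non-principal ultrafilter. Let $B$ be a power series ring over $O$, with maximal ideal $\m$. Matrices of bounded size over the finite rings $B/\m^j$ have a limit over $B$. Elements of $(B/\m^j)\otimes\breve O$ have a limit in $B\hat\otimes O^*$. Here $O^*$ is the inverse limit of the ultrapowers of $\breve O/\varpi^i$, a complete discrete valuation ring. After taking limits we extend scalars to $O^*$ without changing the notation. Identities and divisibilities pass to the limit.

The following remark is used whenever we choose a prime. Let $L_\infty$ be the field cut out by $\ad$ and $\bar\epsilon$. Then $\Gal(L_\infty/\Q(\mu_p))$ has no quotient of order $p$, because $\Delta$ has none and $\g$ has no trivial constituent. So $L_\infty$ is linearly disjoint from every Galois $p$-extension of $\Q(\mu_p)$.

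\subsection{Horizontal characters}
Fix $N,N'\ge1$. Choose a prime $q\notin S$ that is inert in $K$ and splits completely in $\Q(\mu_{p^{N+1}},p^{1/p^{N+1}})$. For $i\le N+1$, let $C_i$ be the quotient of order $p^i$ of $\Gal(\Q(\mu_q)/\Q)$. The prime $p$ is trivial in it. Put
$$G=\Gamma_{N'}\times C_N,\qquad G^+=\Gamma_{N'+1}\times C_{N+1}.$$
Call a character of $G$ or $G^+$ \emph{good} if it is non-trivial on the second factor. Let $\cD=O[G]/(\sum_{\sigma\in C_N}\sigma)$. Its characters are the good characters of $G$.

For each large $j$, Kummer theory and Chebotarev's theorem give a prime $\ell_0\equiv1\pmod{p^j}$, inert in $K$, with the following properties.
\begin{itemize}
\item Its Frobenius acts on $\ad/p^j$ as a fixed element $g_0$ of finite order prime to $p$.
\item Its Frobenius in $G^+$ is a fixed generator $\sigma_0$ of $C_{N+1}$.
\item The primes of $S\cup\{q\}$ all have the same image, a generator, in $(\Z/\ell_0)^\times\otimes\Z/p^j$.
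\end{itemize}
Put $U=1+T$. Let $\Psi$ be the character of conductor $\ell_0$, with values in $O[[T]]/\m^j$, such that $\Psi(v)=U$ for all $v\in S\cup\{q\}$. Evaluate $\theta$ and $\xi^\flat$, for the set $S\cup\{q,\ell_0\}$, at $\Pi$ and at the product of $\Psi$ with the tautological character of $G^+$. In the limit we get $\theta^\Pi,\xi^{\flat\Pi}\in O[G^+][[T]]$. A subscript $\chi$ denotes evaluation at a character $\chi$ of $G^+$.

\begin{lem}\label{orders}
Let $\chi$ be good. If $\chi$ is ramified at $p$, then $\theta^\Pi_\chi$ and $\xi_\chi^{\flat\Pi}$ are non-zero at $T=0$. Otherwise they vanish there to order exactly $n$ and $n-1$ respectively.
\end{lem}
\begin{proof}
At $T=0$, the Euler factor at $\ell_0$ tends to $\det(1-\chi(\sigma_0)g_0)\ne0$. So the first case follows from \eqref{euler}, \eqref{euleran}, Lemma \ref{jac} and $\cA^*(\chi)\neq0$.

In the second case $\chi\Psi(p)=U$. For $\xi^\flat$ we apply the same argument to $\xi^*$ and use \eqref{triv}. For $\theta$ we apply it to the last element of Theorem \ref{integral}(ii), with $S_0=\{q\}$, and use \eqref{trivan}. As $\chi$ is ramified at $q$, the factor $\gamma_q$ is a non-zero constant times a power of $U$.
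\end{proof}

Choose $u\neq1$ in $1+p^{N'+2}\Z_p$ so close to $1$ that, for good $\chi$, neither $\theta_\chi^\Pi$ nor $\xi_\chi^{\flat\Pi}$ vanishes at $U=u^i$ for any $i\ne0$. Put $\varkappa=u^{h_n-h_1}$. Call a monic polynomial in $U$ \emph{auxiliary} if its roots lie in $u^\Z$.

\subsection{Construction of deformations}
Call a prime \emph{admissible} if it splits in $K$, is trivial in $G^+$, and has $\Psi$-value $U$. Fix $\sigma\in I_p$ with $\epsilon(\sigma)=u$. Then $\rho(\sigma)$ acts on the elementary matrix $E_{1n}$ by $\varkappa$. Choose admissible primes
$$\ell_1\equiv1,\qquad\ell_2\equiv\varkappa\pmod{p^j},$$
whose arithmetic Frobenius elements $\phi_1,\phi_2$ act on $\ad/p^j$ as $1$ and as $\sigma$. Put $\Sigma=S\cup\{q,\ell_0,\ell_1,\ell_2\}$.

Let $A_0$ be the power series ring over $O$ that parametrizes a scalar $c$ and two points $y,z$ of the formal diagonal torus of $SL_n$. Let $\tau_i$ generate tame inertia at $\ell_i$. We prescribe the following local deformations over $A_0/\m^j$.
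\begin{itemize}
\item At $\ell_1$: $\phi_1\mapsto z\rho(\phi_1)$ and $\tau_1\mapsto y$.
\item At $\ell_2$: $\phi_2\mapsto\rho(\phi_2)$ and $\tau_2\mapsto1+cE_{1n}$.
\item At the other primes of $\Sigma$: the constant deformation $r$.
\end{itemize}

By a Taylor--Wiles prime we mean an admissible prime $w\equiv1\pmod{p^j}$, not in $\Sigma$, such that $\bar\rho(\Fr_w)$ is regular semisimple. Let $Q$ be a finite set of them. For $\Sigma'\subset\Sigma\cup Q$, write $H^i_{\Sigma'}$ for the cohomology of $G_{\Q,\Sigma\cup Q}$ relative to the decomposition groups at $\Sigma'$. By Poitou--Tate duality, $H^1_\Sigma(\g)$ is dual to $H^2_Q(\g(1))$.

For $w\in Q$, the centralizer $\ft_w\subset\g$ of Frobenius carries all the local cohomology of $\g$, and the bracket vanishes on $\ft_w$. So cup products for the bracket are canonically trivialized at $Q$. This gives a map
\begin{equation}\label{cup}
H^1(G_{\Q,\Sigma},\g)\otimes H^1(G_{\Q,\Sigma},\g(1))\longrightarrow H^2_Q(\g(1)).
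\end{equation}

\begin{lem}\label{TW}
There is a set $Q$, of size bounded independently of $j$, such that $H^1(G_{\Q,\Sigma},\g(1))$ injects into $\bigoplus_{w\in Q}H^1(\Q_w,\g(1))$ and \eqref{cup} is injective.
\end{lem}
\begin{proof}
The groups $H^1$ have bounded dimension. So it suffices to show that a non-zero element of either kernel can be removed by adding one prime.

Let $\mathcal N\subset G_{\Q,\Sigma}$ be the kernel of the action on $\ad/\varpi$ and $\mu_p$. By (Big), restriction to $\mathcal N$ is injective on both groups $H^1$. For a non-zero Galois submodule $W\subset\g$, (Big) also gives an element $s$ that satisfies the conditions on a Taylor--Wiles Frobenius and has $W\not\subset(s-1)\g$. These conditions still hold for $sx$ when $x\in[G_{\Q,\Sigma},\mathcal N]$.

Let $b$ be a non-zero class for $\g(1)$. Take for $W$ the span of $b([G_{\Q,\Sigma},\mathcal N])$. Then $b(sx)\notin(s-1)\g$ for some $x$, and a prime with Frobenius $sx$ detects $b$. So we may assume the first injectivity.

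Let $\sum a_i\otimes b_i\neq0$ lie in the kernel of \eqref{cup}. Then $\sum[a_i\cup b_i]=d\beta$ for a cochain $\beta$ that agrees, up to coboundaries, with the canonical trivializations at $Q$. These trivializations are unramified, so $\beta$ factors through $G_{\Q,\Sigma}$. By the first injectivity, $\beta$ is unique up to a coboundary. The tensor therefore stays in the kernel for $Q\cup\{w\}$ only if
$$\beta(\Fr_w)\equiv\beta_w\pmod{(\Fr_w-1)\g}.$$
Here $\beta_w$ depends only on the action of $\Fr_w$ on $\g$ and on the values $a_i(\Fr_w)$, $b_i(\Fr_w)$.

For $g,h\in\mathcal N$, replacing $s$ by $s[g,h]$ does not change these data. It changes $\beta(s)$ by $\pm s\,\omega(g,h)$, where
$$\omega(g,h)=\sum_i[a_i(g),b_i(h)]-[a_i(h),b_i(g)].$$
So it suffices to show that $\omega\ne0$, and to take for $W$ the span of its values.

The scalar element in (Big) shows that the image of $\mathcal N$ under $((a_i),(b_i))$ is the product of its two projections. So we may restrict to those $g$ with all $b_i(g)=0$, without losing any value of $(a_i(g))$. The tensors $\sum a_i(g)\otimes b_i(h)$ span a non-zero $\Delta\times\Delta$-submodule of $\g\otimes\g$. It contains some $W_i\otimes W_{i'}$, on which the bracket is non-zero.
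\end{proof}

Fix such a set $Q$ and a basis $t_1,\dots,t_e$ of $H^1_\Sigma(\g)$. Along the ultrafilter, $e$ and $|Q|$ are constant. Put $A=A_0[[x_1,\dots,x_e]]$. We call the point $y=z=1$, $c=x_i=0$ the origin.

\begin{lem}\label{family}
There is a deformation $r_j$ of $\bar r$ over $A/\m^j$, unramified outside $\Sigma\cup Q$, with isomorphisms to the prescribed local deformations at $\Sigma$. It equals $r$ at the origin, and its derivative along $x_i$ is $t_i$.
\end{lem}
\begin{proof}
The representation $r$ and the classes $t_i$ define such data over the quotient $(O/\varpi^j)\times_\F\F[x]/(x)^2$ of $A/\m^j$. We lift along small extensions, keeping the determinant and the multiplier fixed. The obstructions lie in $H^2_\Sigma(\g)$. By duality and Lemma \ref{TW}, this group injects into $\bigoplus_{w\in Q}H^2(\Q_w,\g)$. At $w\in Q$ any deformation is a sum of characters. These lift, because $w\equiv1\pmod{p^j}$ and $p^j$ kills $(1+\m)/(1+\m^j)$.
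\end{proof}

Put $B_0=A_0[[T]]$ and $B=A[[T]]$. The maps $R^{\Sigma\cup Q}_\Q\to A/\m^j$ and the characters $\Psi$ give, in the limit, elements $\theta,\xi,\xi^0,\xi^\eta,\xi^\flat$ of $B[G^+]$. At the origin, $\theta$ and $\xi^\flat$ equal $\theta^\Pi$ and $\xi^{\flat\Pi}$ times the Euler factors at $\ell_1$, $\ell_2$ and $Q$. Up to units, these factors are auxiliary polynomials with roots $u^i$, $i\ge0$.

\subsection{Irreducibility of the Selmer determinant}
For a root $\alpha$ of $SL_n$ put $X_\alpha=\alpha(z)U-1$ and $Y_\alpha=\alpha(y)-1$.

\begin{prop}\label{irr}
For every character $\chi$ of $G$ there is a factorization $\xi^0_\chi=\beta_\chi P_\chi$ with the following properties.
\begin{itemize}
\item[(i)] $\beta_\chi\in O[[T]]$ is prime to $p$. It divides the product of an auxiliary polynomial and of $L_v(1,\ad^0\otimes\chi\Psi)^{-1}$ for $v\in S\cup\{q\}$, $v\ne p$.
\item[(ii)] Let $\zeta,\zeta'\neq1$ be $p$-power roots of unity. Then $\xi^0_\chi$ vanishes identically on $\{y=1,\ \alpha(z)\zeta=1,\ U=\zeta'\}$ only if $\zeta'=\zeta^{\pm1}$.
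\item[(iii)] $P_\chi$ vanishes on $\{c=0,\ U=\varkappa\}$.
\item[(iv)] $P_\chi$ is prime in $B$. It divides no non-zero element of $A$ or of $O[[T]]$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: a normal form.} We work modulo $\m^j$, with $V=\ad^0r_j\otimes(\chi\Psi)^{-1}$. For $w\in Q$ we have $R\Gamma(\Q_w,V)=R\Gamma(\Q_w,\ft_w\otimes\Psi^{-1})$, where $\ft_w$ now denotes the lifted Cartan subalgebra. Let $\mathcal C$ be $R\Gamma(G_{\Q,\Sigma\cup Q},V)$ with the local condition $R\Gamma(\F_w,\ft_w\otimes\Psi^{-1})$ imposed at each $w\in Q$. In the limit, imposing these conditions divides the Selmer determinant by $T^{(n-1)|Q|}$.

Residually $\mathcal C$ is $R\Gamma(G_{\Q,\Sigma},\g)$, so it has a minimal free model $\mathcal C^1\to\mathcal C^2$. The complex $\bigoplus_{v\in\Sigma}R\Gamma(\Q_v,V)$ comes from $B_0$. Let $L=\bigoplus L_v$ be a minimal free model of it over $B_0$. Let $L_-$ be such a model of $R\Gamma(\Q_p,V/V^+)$; it lies in degrees $0$ and $1$.

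Since $H^0(\Q,\g(1))=0$, the localization map $\mathcal C^2\to L^2\otimes B$ is onto. Write $\mathcal C^2=(L^2\oplus L')\otimes B$. Localization and the second component of the differential define a matrix
$$\phi\colon\mathcal C^1\to(L^1\oplus L')\otimes B.$$
Its residual cokernel is the compactly supported group $H^2_c(G_{\Q,\Sigma},\g)$. In the limit,
$$\xi^0_\chi\doteq T^{(n-1)|Q|}\det(D\phi\mid D').$$
Here $D\colon L^1\oplus L'\to L^2\oplus L'\oplus L_-^1$ and $D'\colon L_-^0\to L_-^1$ are the natural maps, both defined over $B_0$.

Expand the determinant as $\sum_Ig_I\phi_I$, where the $\phi_I$ are the maximal minors of $\phi$ and $g_I\in B_0$. Since $D$ is block diagonal, the $g_I$ generate an ideal $\fa=\prod_{v\in\Sigma}\fa_v$. For $v\ne p$, $\fa_v$ is the Fitting ideal of $H^2(\Q_v,V)=V(-1)_{G_{\Q_v}}$. At $p$ the map $L^1_p\to L^1_-$ is onto, by (Ord), so $\fa_p$ is the ideal of maximal minors of $D'$.

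\emph{Step 2: $\phi$ is generic.} The residual derivative of $\phi$ along $x_i$ induces a map $H^1(G_{\Q,\Sigma},\g)\to H^2_c(G_{\Q,\Sigma},\g)$. It is the obstruction to deforming a class $a$ while keeping its restrictions at $\Sigma$ constant. So it sends $a$ to $\pm[t_i\cup a]$. Cup products are associative and the trace form is invariant. Hence the pairing of this class with $b\in H^1(G_{\Q,\Sigma},\g(1))$ is $\pm\langle t_i,[a\cup b]\rangle$. By Lemma \ref{TW}, the derivatives therefore span all linear maps $H^1\to H^2_c$.

Adjoin a square matrix $x'$ of new variables and replace $\phi$ by $\phi(1+x')$. This multiplies all the $\phi_I$ by one unit. The entries of $\phi$, minus constants, are now part of a system of coordinates over $B_0$. We draw two conclusions.
\begin{itemize}
\item[(a)] A form $\sum g_I\phi_I$ vanishes identically above a point of $\mathrm{Spec}\,B_0$ only if all the $g_I$ vanish at that point.
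\item[(b)] Over a regular quotient of $B_0$, consider two such forms, each with coprime coefficients. If one involves a row of $\phi$ that the other does not, they are coprime.
\end{itemize}
Statement (a) is the linear independence of the minors. For (b), note that a form with coprime coefficients is an irreducible polynomial in the entries of $\phi$. Indeed each factor is invariant under $SL(\mathcal C^1)$, so its degree is a multiple of the rank of $\mathcal C^1$. Coprime polynomials remain coprime after a flat extension.

\emph{Step 3: the local ideals.} Let $\beta_v$ be the greatest common divisor of $\fa_v$.
\begin{itemize}
\item For $v\in S\cup\{q\}$ with $v\ne p$, the element $\beta_v$ is prime to $p$ because $\Psi(v)=U$. After inverting $p$, $\fa_v$ is generated by the Euler factor. By temperedness, this factor does not vanish at roots of unity.
\item The ideals $\fa_p$ and $\fa_{\ell_0}$ come from $O[[T]]$ and vanish only where $T=0$.
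\item $\fa_{\ell_1}=T^{n-1}\prod_\alpha(X_\alpha,Y_\alpha)$.
\item The ideal $\fa_{\ell_2}$ comes from $O[[c,T]]$. It contains the Euler factor at $\ell_2$, and modulo $c$ it is generated by it. That factor has a zero of order $n-1$ at $U=\varkappa$. When $c$ is inverted, the $\tau_2$-coinvariants are $\mathfrak{sl}_n/[E_{1n},\mathfrak{sl}_n]$, in which one line of the centralizer of $\rho(\sigma)$ dies. So $\beta_{\ell_2}$ has order at most $n-2$ at $\varkappa$, and $\beta_{\ell_2}^{-1}\fa_{\ell_2}\subset(c,U-\varkappa)$.
\end{itemize}
Put $\beta_\chi=T^{(n-1)|Q|}\prod\beta_v$. Then (i) and (iii) follow, and (ii) follows from (a). The coefficient ideal of $P=P_\chi$ is $\prod\beta_v^{-1}\fa_v$. There are at least two roots, and $\ell_2$ contributes a proper ideal. So $P\in\m^3$.

\emph{Step 4: irreducibility.} Fix a root $\alpha$. The corresponding row of $D$ is $(X_\alpha,Y_\alpha)$. Expanding along it gives
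$$P=X_\alpha P_1+Y_\alpha P_2,$$
where each $P_i$ involves a row of $\phi$ that the other does not.

Let $Z_\alpha$ be the regular subscheme $X_\alpha=Y_\alpha=0$. On it, the ideal $(X_{-\alpha},Y_{-\alpha})$ becomes $(T)$. Every other factor of the coefficient ideal of $P_i$ has no common divisor there. By (b), $\gcd(P_1,P_2)=T$ on $Z_\alpha$.

Write $P=P'P''$, where $P'$ is a prime factor vanishing on $Z_\alpha$. Working modulo $(X_\alpha,Y_\alpha)^2$, we see that $P''|_{Z_\alpha}$ divides $P_1$ and $P_2$. So it divides $T$.

Suppose that $P''$ is not a unit. Then $P''|_{Z_\alpha}\doteq T$. So $P''\notin\m^2$, $P''$ is prime, and $P''$ vanishes on $Z_\alpha\cap Z_{-\alpha}$. Modulo $Y_\alpha$ we have $P=X_\alpha X_{-\alpha}P_3$. By (a), $P_3$ does not vanish identically on $Z_\alpha\cap Z_{-\alpha}$. Since $P''$ does not vanish on $Z_\alpha$, it is divisible by $X_{-\alpha}$ modulo $Y_\alpha$. So $P''$ vanishes on $Z_{-\alpha}$. The same argument for $-\alpha$ now gives $P'\notin\m^2$. This contradicts $P\in\m^3$. Hence $P$ is prime.

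Finally, $P$ vanishes on $Z_\alpha$, which dominates both $\mathrm{Spec}\,O[[T]]$ and the divisor $Y_\alpha=0$ of $\mathrm{Spec}\,A$. Since $Y_\alpha\nmid P$, this proves the rest of (iv).
\end{proof}

\subsection{The divisibility}
\begin{prop}\label{div}
If $\chi$ is a good character of $G$, then $P_\chi$ divides $\theta_\chi$.
\end{prop}
\begin{proof}
We first examine $\xi^\eta_\chi\in O[[T]]$. Since $p\nmid h_K$ and $\ell_0$ is inert, the complex $C_\eta^*(\Psi)$ for the set of primes dividing $p\ell_0d_K$ is acyclic. By \eqref{triv} and \eqref{euler}, $\xi^\eta_1$ is then $T$ times a product of Euler factors, up to a unit. It is prime to $p$ and vanishes at no root of unity $U\neq1$. Every $\xi^\eta_\chi$ is congruent to it modulo $\varpi$, and so is non-zero.

Let $\chi'$ be a character of $G^+$ that is faithful on both factors. Let $\zeta$ be a $p$-power root of unity of large order. Apply Corollary \ref{bc} to the cyclic field cut out by $\chi\Psi|_{U=\zeta}$. This field has one place above $p$, since $\Psi(p)=U$. Evaluating at $\chi'\Psi$ and passing to the limit, we find that
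\begin{equation}\label{key}
\theta_\chi(\zeta)\quad\text{divides}\quad\prod_{\zeta^a\ne1}\xi_{\chi^a}(\zeta^a)\cdot\prod_a\theta_{\chi^a\chi'}(\zeta^aU)\quad\text{in }A[\zeta][[T]].
\end{equation}
Here $a$ runs modulo the order of $\zeta$, and arguments in parentheses are values of $U$.

On $y=1$ the family is unramified at $\ell_1$, so $\theta_\chi$ is divisible there by the Euler factor at $\ell_1$. Hence $\theta_\chi(\zeta)$ vanishes on the irreducible locus
$$Z=\{y=1,\ \alpha(z)\zeta=1\}.$$
We now determine which factors on the right of \eqref{key} can vanish on $Z$.

The finitely many elements $\theta_{\chi^a\chi'}$ are non-zero on $y=1$, by Lemma \ref{orders}. So for all but finitely many $\zeta$, none of them vanishes identically on $Z$. The constants $\xi^\eta_{\chi^a}(\zeta^a)$ are non-zero, because $\zeta^a$ has large order whenever $\chi^a\neq1$. By Proposition \ref{irr}(ii), $\xi^0_{\chi^a}(\zeta^a)$ can vanish on $Z$ only for $a=\pm1$, and it is never zero in $A[\zeta]$.

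So $\theta_\chi(\zeta)\ne0$, and a prime factor of it that vanishes on $Z$ must divide $P_{\chi^a}(\zeta^a)$ with $a=\pm1$. One sign $a$ occurs for roots $\zeta$ of infinitely many orders. Then $\theta_\chi$ and $P_{\chi^a}(U^a)$ both lie in infinitely many primes of $B$ of height two. Hence the prime element $P_{\chi^a}(U^a)$ divides $\theta_\chi$.

Suppose that $a=-1$. By Proposition \ref{irr}(iii), $\theta_\chi$ vanishes at the origin when $U=\varkappa^{-1}$. But $\theta^\Pi_\chi$ does not vanish there, by the choice of $u$. Nor do the Euler factors at $\ell_1$, $\ell_2$ and $Q$, whose roots are $u^i$ with $i\geq0$. So $a=1$.
\end{proof}

\begin{lem}\label{prim}
The polynomial $e_\chi=\prod_{v\in S-\{p\}}L_v(1,\ad\otimes\chi\Psi)^{-1}$, formed with $\Pi$, divides $\theta_\chi$ in $B[1/p]$.
\end{lem}
\begin{proof}
For $v\ne p$, the $\gamma$-factor of the universal local deformation is a quotient of two Laurent polynomials whose extreme coefficients are units. It specializes to the usual $\gamma$-factor at each point \cite[Thm.~1.1]{HM}. Let $\theta'$ be the element of Theorem \ref{integral}(ii) for $S_0=S-\{p\}$. After clearing denominators, its relation with $\theta$ passes to the limit. Our family is constant at the primes of $S$, so
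$$e_\chi\,\theta'_\chi=\theta_\chi\prod_{v\in S_0}\varepsilon_v\cdot L_v(0,\ad\otimes(\chi\Psi)^{-1})^{-1},$$
where each $\varepsilon_v$ is a monomial in $U$. By temperedness, the complex roots of $e_\chi$ have $|U|>1$, while those of the last product have $|U|\le1$. So these two polynomials are coprime.
\end{proof}

For $m\ge1$, let $\kappa_m$ be the value of $\kappa_{\Q_m}$ at $\Pi$, and write $\Nm_m$ for $\Nm_{\Q_m}$. By \eqref{euler} and \eqref{euleran}, the valuation of $\kappa_m$ does not depend on the set of primes used.

\begin{prop}\label{quot}
We have $\theta^\Pi=w\,\xi^{\flat\Pi}$ for some $w\in\cD[[T]]$. If $\chi$ is good and unramified at $p$, then $w_\chi$ vanishes at $T=0$. Moreover $\kappa_m\Nm_mw$ is integral for $m\le N'$.
\end{prop}
\begin{proof}
By Propositions \ref{irr} and \ref{div} and Lemma \ref{prim}, there is an auxiliary polynomial $b$ such that $\xi^\flat_\chi$ divides $b\theta_\chi$ in $B[1/p]$ for all good $\chi$. The norm $\prod_\chi\xi^\flat_\chi$ is prime to $p$. So $p,\xi^\flat$ is a regular sequence in $B\otimes\cD$, and $\xi^\flat$ divides $b\theta$ in that ring.

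Now specialize at the origin and put $w=\theta^\Pi/\xi^{\flat\Pi}$. Then $b'w\in\cD[[T]]$ for an auxiliary polynomial $b'$. By Lemma \ref{orders} and the choice of $u$, no $w_\chi$ has a pole at a root of $b'$. So $w\in\cD[[T]][1/p]$. Since $b'$ is not a zero divisor modulo $p$, we get $w\in\cD[[T]]$. The vanishing statement follows from Lemma \ref{orders}.

Let $\theta_m\in B[G]$ be the limit of the images of $\theta_{\Q_m}$. At each finite level, $\theta_m$ and $\Nm_m\theta$ are proportional, with a ratio independent of the character. So for a second variable $U'$ we have, in the limit,
$$\theta_{m,\chi}(U)\,(\Nm_m\theta)_\chi(U')=\theta_{m,\chi}(U')\,(\Nm_m\theta)_\chi(U).$$
For good $\chi$ the element $(\Nm_m\theta)_\chi$ is non-zero. Comparing coefficients in $U'-1$ shows that it divides $a\,\theta_{m,\chi}$ for some non-zero $a\in A$. By Propositions \ref{div} and \ref{irr}(iv), $\prod_\psi P_{\psi\chi}$ divides $\theta_{m,\chi}$, where $\psi$ runs over the characters of $\Gamma_m$.

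As above, $\Nm_m\xi^\flat$ then divides $b''\theta_m$ in $B\otimes\cD$, for some $b''\in O[[T]]$ prime to $p$. At the origin, $\theta_m\doteq\kappa_m\Nm_m\theta$. So $\kappa_m\Nm_mw$ becomes integral after multiplication by an element of $O[[T]]$ prime to $p$. It is therefore integral.
\end{proof}

\subsection{Proof of the main theorems}
Let $\theta_\infty,\xi_\infty,\xi^\flat_\infty\in\Lambda$ be the elements attached to $\Pi$, to $S$ and to the tautological character of $\Gamma$. By Lemma \ref{char}, $\xi_\infty\doteq(\gamma_0-1)\xi_\infty^\flat$.

\begin{thm}\label{main}
Under the hypotheses of Theorem \ref{thm1}, $\theta_\infty\doteq\varpi^a\xi_\infty$ for some $a\ge0$.
\end{thm}
\begin{proof}
We work in $O^*[[\Gamma]]$. Put $T=0$ in Proposition \ref{quot}. The Euler factors of $\eta$ at $\ell_0$ and $q$ are units. The Euler factor of $\ad^0$ at $\ell_0$ is not a zero divisor in $\cD$, so we may cancel it. Then apply the map $\cD\to(O/p^N)[\Gamma_{N'}]$ that sends $C_N$ to $1$. By \eqref{euler} and \eqref{euleran},
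$$L_q(1,\ad^0\otimes\,\cdot)^{-1}\big(\theta_\infty-w_{N,N'}\,\xi_\infty^\flat\big)\equiv0\pmod{p^N,\ \gamma_0^{p^{N'}}-1},$$
where $w_{N,N'}$ lifts a unit multiple of the image of $w$. By the vanishing statement in Proposition \ref{quot}, we can choose $w_{N,N'}$ in the ideal $(\gamma_0-1)$.

In a complete noetherian local ring, multiplication by a non-zero-divisor is a closed embedding, by the Artin--Rees lemma. The Euler factor at $q$ does not depend on $N'$ and is not a zero divisor modulo $p^N$. Let $N'$ and then $N$ tend to infinity. We get a sequence of elements $w_{N,N'}$ such that $w_{N,N'}\xi^\flat_\infty\to\theta_\infty$. Since $\xi^\flat_\infty\neq0$, this sequence converges to some $w_\infty\in(\gamma_0-1)$. Thus $\theta_\infty=g\,\xi_\infty$ with $g$ integral, and $w_\infty\doteq(\gamma_0-1)g$.

By Corollary \ref{bc}, $\kappa_m^{-1}\doteq\prod_{\psi\ne1}\psi(g)$, where $\psi$ runs over the characters of $\Gamma_m$. Ideals are closed, so the last part of Proposition \ref{quot} shows that this number divides $\Nm_mw_\infty$.

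Normalize valuations by $v(p)=1$, and let $\mu$ and $\lambda$ be the Iwasawa invariants of $g$. The valuation of $\kappa_m^{-1}$ is $p^m\mu+\lambda m+O(1)$, and the $\mu$-invariant of $\Nm_mw_\infty$ is $p^m\mu$. So $\lambda m$ is bounded, and $\lambda=0$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm1}}
If $\psi$ has conductor $p^e>1$, then
$$\gamma_p(1,\bb\otimes\psi)^{-1}=G(\psi^{-1})^{n(n+1)/2}\prod_{i<i'}(\alpha_{i'}/\alpha_i)^e.$$
Let $\mathcal L_\eta\in\Lambda$ be the Kubota--Leopoldt element with values $L(0,\eta\psi^{-1})$. It generates $(\gamma_0-1)$, by Mazur--Wiles and Lemma \ref{char}. After multiplication by a group element, its values are a constant times $G(\psi^{-1})L(1,\eta\psi)$. Put
$$\mathcal L=\varpi^{-a}\,\theta_\infty\,\mathcal L_\eta^{-1}\prod_{v\in S-\{p\}}L_v(1,\ad\otimes\,\cdot).$$
By Theorem \ref{main} and Lemma \ref{char}, $\mathcal L$ generates the characteristic ideal of $X(\ad^0)$. It has the stated values, with $\Omega$ a constant multiple of $\varpi^a\cA^*(1)/J_\Q(\Pi)$.\qed

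\subsubsection{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}
We first find $K$, following Ito \cite{It}. For $a=1,2$, the element $\pi=a+\sqrt{a^2-p}$ has norm $p$. So $p$ splits in $\Q(\pi)$, whose class number is less than $p$. By Gold's criterion \cite{Go}, $\lambda_p>1$ if and only if $\log_p\pi\equiv0\pmod{p^2}$ in the completion where $\pi$ is a unit. There
$$\log_p\pi\equiv\log_p(2a)-p/(4a^2)\pmod{p^2}.$$
If this vanished for both values of $a$, then $p$ would divide $7$. So one of the two fields satisfies (Cl). We use this field when $j$ is odd.

For $2\le n\le j+1$, the lift $\Sym^{n-1}f$ is cuspidal automorphic \cite[Thm.~A]{NT2}. Let $\Pi_n$ be its unitary base change to $K$. It is cuspidal, regular algebraic and conjugate self-dual, and it satisfies (Ord).

We check (Big). The group $\Delta$ is $\Sym^{n-1}SL_2(\F')$ for a finite field $\F'$, and is enormous for $p>2n+1$ \cite[\S3.2]{GN}. The projective image of $\bar\rho_f$ has abelianization of order at most $2$, which gives the scalar element. We have $\g=\bigoplus_{i=1}^{n-1}W_i$ with $W_i\cong\Sym^{2i}$. The module $W_i$ contains $e_+^i$ and $e_-^i$, where $e_\pm$ are the raising and lowering operators. Since $e_-^{i'}$ does not preserve $\ker e_+^i$, we have $[W_i,W_{i'}]\ne0$.

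The transpose for the invariant form acts on $W_i$ by $(-1)^i$. As $G_\Q$-modules with their filtrations at $p$, we therefore have
$$\ad^0(\Pi_n)=\bigoplus_{i=1}^{n-1}\Sym^{2i}\rho_f\otimes{\det}^{-i}\otimes\eta^{i+1}.$$
Thus $\ad^0(\Pi_{j+1})=\ad^0(\Pi_j)\oplus M_j$. Selmer groups and $L$-functions decompose accordingly. Let $\mathcal L(\Pi_n)$ be given by Theorem \ref{thm1}, and put $\mathcal L(\Pi_1)=1$. Then $\mathcal L_j=\mathcal L(\Pi_{j+1})/\mathcal L(\Pi_j)$ generates the characteristic ideal of $X(M_j)$. In particular it lies in $\Lambda$. The values of $\mathcal L(\Pi_j)$ at the characters $\psi\ne1$ are non-zero, so dividing the two interpolation formulas proves Theorem \ref{thm2}.

For a non-CM elliptic curve, Serre's theorems show that $\bar\rho_f$ is surjective for almost all $p$, and that the primes with $a_p\in\{0,\pm1\}$ have density zero. This gives Corollary \ref{cor}.\qed

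\begin{thebibliography}{LLSS}
\bibitem[Al]{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[ACC]{ACC} P. Allen, F. Calegari, A. Caraiani et al., \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[BGGT]{BGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BKL]{BKL} A. Beilinson, G. Kings, A. Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. 371 (2018).
\bibitem[BCG]{BCG} N. Bergeron, P. Charollois, L. Garc\'ia, \emph{Transgressions of the Euler class and Eisenstein cohomology of $GL_N(\Z)$}, Jpn. J. Math. 15 (2020).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Archimedean theory and $\epsilon$-factors for the Asai Rankin--Selberg integrals}, in: Relative trace formulas, Springer, 2021.
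\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CS]{CS} J. Coates, C.-G. Schmidt, \emph{Iwasawa theory for the symmetric square of an elliptic curve}, J. reine angew. Math. 375/376 (1987).
\bibitem[Fl]{Fl} Y. Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France 116 (1988).
\bibitem[GN]{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Go]{Go} R. Gold, \emph{The nontriviality of certain $\Z_l$-extensions}, J. Number Theory 6 (1974).
\bibitem[Gr]{Gr} R. Greenberg, \emph{Iwasawa theory for $p$-adic representations}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[GV]{GV} R. Greenberg, V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).
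\bibitem[GHL]{GHL} H. Grobner, M. Harris, E. Lapid, \emph{Whittaker rational structures and special values of the Asai $L$-function}, Contemp. Math. 664 (2016).
\bibitem[HM]{HM} D. Helm, G. Moss, \emph{Deligne--Langlands gamma factors in families}, arXiv:1510.08743.
\bibitem[Hi]{Hi} H. Hida, \emph{Adjoint Selmer groups as Iwasawa modules}, Israel J. Math. 120 (2000).
\bibitem[It]{It} A. Ito, \emph{On certain infinite families of imaginary quadratic fields whose Iwasawa $\lambda$-invariant is equal to $1$}, arXiv:1212.1392.
\bibitem[KN]{KN} D. Kriz, A. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.
\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su, B. Sun, \emph{Rankin--Selberg convolutions for $GL(n)\times GL(n)$ and $GL(n)\times GL(n-1)$ for principal series representations}, arXiv:2109.05272.
\bibitem[LW]{LW} D. Loeffler, C. Williams, \emph{$p$-adic Asai $L$-functions of Bianchi modular forms}, arXiv:1802.08207.
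\bibitem[LZ]{LZ} D. Loeffler, S. L. Zerbes, \emph{An Euler system for the adjoint of a modular form}, arXiv:2312.04665.
\bibitem[MR]{MR} B. Mazur, L. Roberts, \emph{Local Euler characteristics}, Invent. Math. 9 (1970).
\bibitem[Na]{Na} K. Namikawa, \emph{A construction of $p$-adic Asai $L$-functions for $GL_2$ over CM fields}, arXiv:1912.07251.
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem[NT1]{NT1} J. Newton, J. Thorne, \emph{Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem[NT2]{NT2} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).
\bibitem[Ra]{Ra} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).
\bibitem[Ri]{Ri} T. Ricoul, \emph{Stable base change from unitary groups in three variables and integral relation of automorphic periods}, arXiv:2609.26500.
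\bibitem[TU]{TU} J. Tilouine, E. Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.
\bibitem[U1]{U} E. Urban, \emph{On Euler systems for adjoint Hilbert modular Galois representations}, arXiv preprint, February 2021.
\bibitem[U2]{U2} E. Urban, \emph{Selmer groups and the Eisenstein--Klingen ideal}, Duke Math. J. 106 (2001).
\bibitem[Zh]{Zh} W. Zhang, \emph{Automorphic period and the central value of Rankin--Selberg $L$-function}, J. Amer. Math. Soc. 27 (2014).
\end{thebibliography}
\end{document}
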